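# Uniqueness and stability of lattice solitary waves of arbitrary amplitude

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Fermi–Pasta–Ulam–Tsingou chain or a centred discrete conservation law with strictly convex potential has at most one positive solitary wave of each supersonic speed, and that this wave is nondegenerate. This covers the classical α- and β-chains and the Hertz chain. For discrete conservation laws we also prove the energy criterion at every amplitude: the wave is linearly stable if its energy increases with its speed, and linearly unstable if it decreases. Finally, we prove nonlinear asymptotic stability in the energy space. This holds unconditionally for all power-law fluxes, and in the absence of embedded eigenvalues for general fluxes. No integrability or small parameter is used.

## 1. Introduction

We study the centred discrete conservation law

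$$\dot u_j+\tfrac12\big(f(u_{j+1})-f(u_{j-1})\big)=0 \tag{1}$$

and the Fermi–Pasta–Ulam–Tsingou (FPUT) chain in strain variables,

$$\ddot u_j=f(u_{j+1})-2f(u_j)+f(u_{j-1}). \tag{2}$$

Here $j\in\mathbb Z$, $f=\Phi'$ and $f(0)=\Phi(0)=0$. A solitary wave is a solution $u_j=U(j-ct)$ with $U(\pm\infty)=0$. Other constant backgrounds reduce to this case by shifting $f$. After integration, the profile equation is

$$\sigma U=k*f(U), \tag{3}$$

where $k=\frac12\mathbf 1_{[-1,1]}$ and $\sigma=c$ for (1), while $k=(1-|x|)_+$ and $\sigma=c^2$ for (2).

### Previous results

Herrmann [8] constructed periodic waves of (1) and named uniqueness and stability as open problems. Recent work on (1) includes [12, 18]. For FPUT chains, the existence of solitary waves is well understood [5, 9, 17, 19]. Much less is known about uniqueness and stability.

* Friesecke and Pego [4] proved local uniqueness and asymptotic stability of FPUT waves in the near-sonic limit. Mizumachi [15] extended stability to the energy space.
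* The solitons of the integrable Toda chain are stable at every amplitude [15, 16].
* Herrmann and Matthies [10] proved local uniqueness and stability in the high-energy limit for singular potentials.
* In [11] they conjectured that, for unimodal $k$ and superlinear $f$, nonnegative even unimodal solutions of (3) are determined by $\sigma$. They proved this for solitary waves when $f$ is piecewise linear with two slopes.
* Cuevas-Maraver, Kevrekidis, Vainchtein and Xu [3] showed that the spectral stability of a lattice wave changes where its energy changes monotonicity as a function of speed. This criterion does not exclude other instabilities.

### Results

We assume throughout:

**(K)** $k$ is an even, log-concave probability density on $\mathbb R$.

**(F)** $f\in C^1([0,u_*))$ for some $u_*\le\infty$, $f(0)=0$, and $f'>0$ on $(0,u_*)$.

Write $Kg=k*g$ and $\sigma_0=f'(0)\ge0$. A *pulse* is a continuous solution $U:\mathbb R\to[0,u_*)$ of (3) with $U\not\equiv0$ and $U(\pm\infty)=0$. Let $C_\gamma$ be the Banach space of even continuous functions with $\sup e^{\gamma|x|}|U(x)|<\infty$.

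**Theorem 1 (uniqueness and nondegeneracy).** *Let $\sigma>\sigma_0$.*

*(a) There is at most one pulse up to translation. After a translation it is even, positive and exponentially decaying, and $U'<0$ on $(0,\infty)$.*

*(b) Let $w=f'(U)$. The operator $\sqrt w K\sqrt w$ on $L^2(\mathbb R)$ has a simple eigenvalue $\lambda_1>\sigma$, and a simple eigenvalue $\sigma$ with eigenfunction $\sqrt w\,U'$. The rest of its spectrum is a compact subset of $(-\sigma,\sigma)$.*

*(c) The set of $\sigma>\sigma_0$ admitting a pulse is open. Locally, the even pulse is a $C^1$ function of $\sigma$ with values in some $C_\gamma$, $\gamma>0$. If $u_*=\infty$, $f$ is convex and $f(u)/u\to\infty$, then this set is all of $(\sigma_0,\infty)$.*

This proves the solitary case of the conjecture of [11] for log-concave kernels, which include all three model kernels considered there. Uniqueness needs neither a shape constraint nor convexity of $f$. It applies to the α- and β-chains, to Lennard-Jones compression waves, and to the Hertz chain with or without precompression.

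If $f(u)\ge\sigma_0u$ on all of $\mathbb R$, as for the α-chain and the Hertz chain, then positivity is automatic, because (3) gives $\sigma\inf U\ge\sigma_0\inf U$. Thus Nesterenko's wave is the only solitary wave of the Hertz chain $f(u)=u_+^{3/2}$, up to translation, scaling and direction of travel.

The remaining results concern (1). Let $U_c$ be the even pulse of speed $c>\sigma_0$. We identify profiles with their restrictions to $\mathbb Z$, and set

$$H(u)=\sum_j\Phi(u_j),\qquad E(c)=H(U_c),\qquad (Sv)_j=v_{j+1},\qquad \nabla=\tfrac12(S-S^{-1}).$$

The energy $H$ is conserved. The linearization of (1) about the wave is

$$\dot v=-\nabla\big(w(t)v\big),\qquad w_j(t)=f'\big(U_c(j-ct)\big). \tag{4}$$

Its monodromy operator is $M:v(0)\mapsto Sv(T)$, where $T=1/c$.

**Theorem 2 (energy criterion).**

*(a) If $E'(c)>0$, there is $C$ such that every solution of (4) satisfies*

$$\inf_\kappa\|v(t)-\kappa U_c'(\cdot-ct)\|_{\ell^2}\le C\|v(0)\|_{\ell^2}\qquad(t\in\mathbb R).$$

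*(b) If $E'(c)<0$, then $M$ has a real eigenvalue $Z$ on $\ell^2$ with $|Z|>1$.*

Call $U_c$ *asymptotically stable in $\ell^q$* if there are $\delta_0,C>0$ with the following property. Whenever $\delta=\|u(0)-U_c\|_{\ell^q}\le\delta_0$, the solution of (1) exists for all $t\ge0$, and there are $c_+$ and $x(t)$ with $x(t)/t\to c_+$ such that

$$|c_+-c|+\sup_{t\ge0}\|u(t)-U_{c_+}(\cdot-x(t))\|_{\ell^q}\le C\delta,$$

$$\lim_{t\to\infty}\|u(t)-U_{c_+}(\cdot-x(t))\|_{\ell^q(\{j\ge x(t)-R\})}=0\quad\text{for every }R.$$

**Theorem 3 (nonlinear stability in the energy space).**

*(a) Let $f(u)=|u|^{p-1}u$ with $p>1$. Then $U_c$ is asymptotically stable in $\ell^{p+1}$ for every $c>0$.*

*(b) Let $f\in C^2(\mathbb R)$ with $f'>0$ on $[0,\infty)$. Suppose that $E'(c)>0$ and that $M$ has no eigenvalue $Z\ne1$ with $|Z|=1$ on $\ell^2$. Then $U_c$ is asymptotically stable in $\ell^2$.*

*(c) Let $f$ be a nonlinear polynomial, convex on $[0,\infty)$, with $f'(0)>0$. Then $E'(c)>0$ for large $c$. Let $(c_*,\infty)$ be the maximal half-line on which $E'>0$. Then $U_c$ is asymptotically stable in $\ell^2$ for all $c>c_*$, except possibly for a bounded set of speeds that can accumulate only at $c_*$.*

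Part (c) includes the discrete Burgers equation on a positive background and the example $\Phi=u^2/2+u^4/4$ of [8].

We do not prove dynamical stability for FPUT chains, and we do not treat periodic waves. We also do not know whether exceptional speeds occur in (c).

### Methods

Two ideas are new, to our knowledge.

The first is to slide one pulse past another. Their difference is an eigenfunction of a weighted convolution operator. We show that it is always the *second* eigenfunction, whose orientation cannot change during the slide.

The second is the operator $L=\frac12\nabla^{-1}(M-M^{-1})$. A lattice has no conserved momentum, which has prevented the use of the Grillakis–Shatah–Strauss argument [7]. We show that $L$ defines a conserved quadratic form of Morse index one, which replaces the missing energy–momentum Hessian.

We also use several known ideas. Lemma 4 is the compound-kernel argument of Gantmacher and Krein [6]. Total positivity and log-concavity have been applied to the linearizations of other equations in [1, 2, 21]. The crossing computation in Section 4 is of the type used in Krein's theory of periodic Hamiltonian systems. Lemma 8 is a lattice version of Martel's virial identity [14]. The weighted spaces and the use of analyticity follow [4, 20], and the splitting of the perturbation in Section 6 is Mizumachi's [15].

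## 2. The two largest eigenvalues

By (K), $k$ is bounded, nonincreasing on $[0,\infty)$, continuous and positive near $0$, and exponentially decaying. Log-concavity gives

$$k(x_1-y_1)k(x_2-y_2)-k(x_1-y_2)k(x_2-y_1)\ge0\qquad(x_1<x_2,\ y_1<y_2). \tag{5}$$

Let $\mathcal W$ be the set of continuous $w:\mathbb R\to(0,\infty)$ with $w(\pm\infty)=\sigma_0$. For $w\in\mathcal W$, the self-adjoint operator $B_w=\sqrt wK\sqrt w$ is a compact perturbation of $\sigma_0K$. Its spectrum outside $[-\sigma_0,\sigma_0]$ is therefore discrete, and the corresponding eigenfunctions are continuous. Put

$$s_n(w)=\inf\{\|B_w-F\|:\operatorname{rank}F<n\}.$$

These numbers list the moduli of those eigenvalues in decreasing order, with multiplicity, and equal $\sigma_0$ once the list is exhausted. They depend continuously on $w$ in the supremum norm.

**Lemma 4.** *Let $w\in\mathcal W$.*

*(i) If $s_1>\sigma_0$, then $s_1>s_2$, and $s_1$ is an eigenvalue with a positive eigenfunction $\phi_1$.*

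*(ii) If $s_2>\sigma_0$, then $s_2>s_3$, and $s_2$ is an eigenvalue with an eigenfunction $\phi_2$ such that $\phi_2/\phi_1$ is strictly monotone.*

*Proof.* We start with a Perron–Frobenius statement. Let $\Omega$ be a connected open subset of $\mathbb R^n$, and let $A$ be a bounded operator on $L^2(\Omega)$ with symmetric kernel $m\ge0$. Write $x\sim y$ if $m$ has a positive lower bound near $(x,y)$. Suppose that there is a connected set $\Omega_0\subset\Omega$ on which $x\sim x$, and that every point of $\Omega$ is related to a point of $\Omega_0$. We claim that a real continuous eigenfunction $\psi$ with eigenvalue $\lambda$, $|\lambda|=\|A\|$, has no zeros, and that $\lambda>0$.

Indeed, $|\langle A\psi,\psi\rangle|\le\langle A|\psi|,|\psi|\rangle$ forces $A|\psi|=\|A\||\psi|$. Hence $\psi(x)=0$ and $x\sim y$ imply $\psi(y)=0$. The zero set is therefore open and closed in $\Omega_0$. A single zero would make $\psi$ vanish on $\Omega_0$, and then everywhere. So $\psi$ has one strict sign, and $\lambda>0$. Two such eigenfunctions cannot be orthogonal.

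Taking $A=B_w$ and $\Omega=\Omega_0=\mathbb R$ proves (i).

For (ii), let $A$ be $B_w\otimes B_w$ acting on antisymmetric functions, which we identify with functions on $\Omega=\{x_1<x_2\}$. Then $\|A\|=s_1s_2$. The kernel of $A$ is the determinant (5) times a positive continuous factor.

Let $d=\sup\{x:k(x)=k(0)\}$ and $\Omega_0=\{x_2-x_1>d\}$, and write $g=x_2-x_1$. If $g>d$, the determinant at $y=x$ is $k(0)^2-k(g)^2>0$, and $x\sim x$. If $g\le d$, take $s=d-g/2$ and $y=(x_1-s,x_2+s)\in\Omega_0$. The determinant is then $k(d-g/2)^2-k(d+g/2)^2>0$, and $x\sim y$. Thus the claim applies.

Let $\phi_2$ be an eigenfunction with eigenvalue $\pm s_2$. By the claim,

$$(\phi_1\wedge\phi_2)(x)=\phi_1(x_1)\phi_2(x_2)-\phi_1(x_2)\phi_2(x_1)$$

has no zero in $\Omega$, and the eigenvalue is $+s_2$. So $\phi_2/\phi_1$ is strictly monotone. If $s_3=s_2$, then $\phi_1\wedge\phi_3$ would be a second such function, orthogonal to the first. This is impossible. ∎

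## 3. Proof of Theorem 1

Let $U$ be a pulse. By (3) its zero set is open and closed, so $U>0$. Choose $\rho\in(\sigma_0/\sigma,1)$ and $\gamma>0$ with $\rho\int ke^{\gamma|x|}<1$. Since $f(U)\le\rho\sigma U$ outside a compact set,

$$U\le\rho KU+Ce^{-\gamma|x|}.$$

Iteration gives $U\le Ce^{-\gamma|x|}$. As $k'$ is a finite measure with exponential tails, $\sigma U'=k'*f(U)$ is continuous and decays exponentially.

### Sliding

Let $U_1,U_2$ be pulses with the same $\sigma$. For $h\in\mathbb R$ set

$$D_h=U_1(\cdot-h)-U_2,\qquad w_h=\int_0^1f'(U_2+tD_h)\,dt.$$

Then $w_h\in\mathcal W$ depends continuously on $h$ in the supremum norm. Subtracting the two profile equations gives

$$B_{w_h}\big(\sqrt{w_h}\,D_h\big)=\sigma\sqrt{w_h}\,D_h. \tag{6}$$

**Lemma 5.** *Let $h_0\ge-\infty$. If $D_h\not\equiv0$ for all $h>h_0$, then $s_2(w_h)=\sigma$ for all $h>h_0$.*

*Proof.* Put $g_i=f(U_i)/U_i\in\mathcal W$. Then $\sqrt{g_i}\,U_i$ is a positive eigenfunction of $B_{g_i}$ with eigenvalue $\sigma$. Lemma 4(i) gives $s_1(g_i)=\sigma>s_2(g_i)$.

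For large $h$, choose real cutoffs with $\chi_1^2+\chi_2^2=1$, $|\chi_i'|\le C/h$, $\operatorname{supp}\chi_1\subset[h/3,\infty)$ and $\operatorname{supp}\chi_2\subset(-\infty,2h/3]$. The commutators $[K,\chi_i]$ have norm $O(1/h)$. As $h\to\infty$, the function $w_h-g_1(\cdot-h)$ tends to zero uniformly on $\operatorname{supp}\chi_1$, and $w_h-g_2$ does so on $\operatorname{supp}\chi_2$. Hence, in operator norm,

$$B_{w_h}=J^*\big(B_{g_1(\cdot-h)}\oplus B_{g_2}\big)J+o(1),\qquad J\psi=(\chi_1\psi,\chi_2\psi).$$

Since $J$ is an isometry, $s_3(w_h)\le\max_is_2(g_i)+o(1)<\sigma$ for large $h$. By (6), $\sigma$ is then $s_1(w_h)$ or $s_2(w_h)$. Also $D_h(0)<0<D_h(h)$ for large $h$, so Lemma 4(i) excludes the first option.

The set $\{h>h_0:s_2(w_h)=\sigma\}$ is thus nonempty, and it is relatively closed. At each of its points, Lemma 4 gives $s_1>\sigma>s_3$. These inequalities persist for nearby $h$, where $\sigma$ is still an eigenvalue by (6). So the set is also open. ∎

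### Parts (a) and (b)

Suppose that $D_h\not\equiv0$ for every real $h$. Let $\phi_{1,h}$ be the positive normalized top eigenfunction of $B_{w_h}$. It is $L^2$-continuous in $h$, because its eigenvalue is simple and isolated. By Lemmas 4 and 5, the function

$$R_h=\sqrt{w_h}\,D_h/\phi_{1,h}$$

is strictly monotone, and $\int R_h\phi_{1,h}^2=0$. Therefore the continuous function

$$\Theta(h)=\int_0^\infty R_h\phi_{1,h}^2\,dx=\int_0^\infty\sqrt{w_h}\,D_h\,\phi_{1,h}\,dx$$

never vanishes. It is positive when $R_h$ is increasing and negative when $R_h$ is decreasing.

For large $|h|$ we have $D_h(0)<0<D_h(h)$. Thus $R_h$ is increasing for $h\gg0$ and decreasing for $h\ll0$. This contradicts the continuity of $\Theta$, and proves uniqueness up to translation.

Applying uniqueness to $U$ and $U(-\cdot)$ shows that a translate of $U$ is even.

Now take $U_1=U_2=U$ and $h_0=0$ in Lemma 5, and let $h\downarrow0$. This gives $s_2(w)=\sigma$ for $w=f'(U)$. Differentiating (3) shows that $\sqrt w\,U'$ is an eigenfunction for $\sigma$. Lemma 4 now gives (b). It also shows that $U'$ has exactly one zero, which completes (a).

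We record one consequence. For $f(u)=u^p$, the function $\sqrt w\,U$ is a positive eigenfunction with eigenvalue $p\sigma$, so it is a multiple of $\phi_1$. Hence

$$U'/U\ \text{ is strictly decreasing when } f(u)=u^p. \tag{7}$$

### Part (c)

Extend $f$ by $\sigma_0u$ for $u<0$. For small $\gamma$, the map $(\sigma,U)\mapsto\sigma U-Kf(U)$ is $C^1$ near the pulse in $\mathbb R\times C_\gamma$. Its derivative in $U$ is

$$(\sigma-\sigma_0K)-K(w-\sigma_0),$$

an invertible operator plus a compact one. It is injective by (b), since $U'$ is odd. The implicit function theorem gives a $C^1$ branch of nonzero solutions. These satisfy $\sigma\inf U\ge\sigma_0\inf U$, so they are pulses.

It remains to prove existence for convex superlinear $f$. We use Krasnosel'skii's theorem [13]: a continuous compact self-map $\mathcal T$ of a closed cone has a fixed point with $r\le\|U\|\le R$, provided $\|\mathcal TU\|<\|U\|$ for $\|U\|=r$ and $\|\mathcal TU\|>\|U\|$ for $\|U\|=R$.

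Fix $\delta>0$ with $k(\delta)>0$, and put $\eta=k(\delta)/(2k(0))$. For $y\ge0$ we have $k(y-\delta)\ge2\eta k(y)$. Hence $Kg(\delta)\ge\eta Kg(0)$ for every even $g\ge0$. Convolution also preserves even unimodal functions. Consequently, for $n>\delta$, the compact map

$$\mathcal TU=\sigma^{-1}K\big(\mathbf 1_{[-n,n]}f(U)\big)$$

preserves the cone of even nonnegative functions in $C[-n,n]$ that are nonincreasing on $[0,n]$ and satisfy $U(\delta)\ge\eta U(0)$. On this cone,

$$f(\eta\|U\|)\int_{-\delta}^{\delta}k\ \le\ \sigma\|\mathcal TU\|\ \le\ f(\|U\|).$$

We obtain positive fixed points $U_n$ with $r\le U_n(0)\le R$, where $r,R>0$ do not depend on $n$.

Extend $U_n$ to $\mathbb R$ by the formula for $\mathcal T$. These functions are uniformly Lipschitz, so a subsequence converges locally uniformly to a nonzero even solution $U$ of (3), nonincreasing on $[0,\infty)$. Its limit $\ell$ at infinity satisfies $f(\ell)=\sigma\ell$. We must show that $\ell=0$.

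Suppose that $\ell>0$. Convexity gives $f'(\ell)>\sigma$, so we can fix $\sigma'\in(\sigma,f'(\ell))$. For $x,y>0$ put $k_o(x,y)=k(x-y)-k(x+y)\ge0$. The function $g=-U_n'\ge0$ satisfies, for almost every $x>0$,

$$\sigma g(x)=\int_0^nk_o(x,y)f'(U_n(y))\,g(y)\,dy+f(U_n(n))\,k_o(x,n). \tag{8}$$

Choose $x_0$ so that $k_o(x,y)>0$ whenever $x,y\ge x_0$ and $|x-y|\le\delta$. Starting from the last term of (8) and moving left in steps, we find that $g>0$ almost everywhere on $[x_0,n]$.

For large $x_1$, the operator with kernel $k_o$ on $L^2(x_0,x_1)$ has top eigenvalue $\nu>\sigma/\sigma'$, as one sees by testing with a constant. It has a nonnegative top eigenfunction $\psi$. For large $n$ in the subsequence, $f'(U_n)\ge\sigma'$ on $[0,x_1]$. Testing (8) against $\psi$ then gives $\sigma\langle g,\psi\rangle\ge\sigma'\nu\langle g,\psi\rangle$ with $\langle g,\psi\rangle>0$, a contradiction. ∎

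## 4. A conserved form and the proof of Theorem 2

From now on $k=\frac12\mathbf 1_{[-1,1]}$, so that $(Kg)'=\nabla g$. Write

$$U=U_c,\qquad Q=f(U),\qquad w=f'(U),\qquad \Lambda=\partial_cU_c.$$

If $v(t)$ solves (4), then so does $Sv(t+T)$. Hence $M^nv(0)=S^nv(nT)$ for all integers $n$. Differentiating the family of waves shows that $U'(j-ct)$ and $\Lambda(j-ct)-tU'(j-ct)$ solve (4). We therefore have, with the $\ell^2$ inner product,

$$MU'=U',\qquad M\Lambda=\Lambda-TU',\qquad U'=T\nabla Q,\qquad E'(c)=\langle Q,\Lambda\rangle. \tag{9}$$

Let $G(t)$ be the propagator of (4) from time $0$. Define a bounded operator on $\ell^2$ by

$$L=I-\frac12S\int_0^Tw(t)G(t)\,dt-\frac12S^{-1}\int_{-T}^0w(t)G(t)\,dt.$$

Integrating (4) over $[0,T]$ and over $[-T,0]$ gives

$$\nabla L=\tfrac12(M-M^{-1}). \tag{10}$$

**Proposition 6.** *The operator $L$ is self-adjoint, $M^*LM=L$, and $L\Lambda=-T^2Q$. Its essential spectrum lies in $(0,\infty)$, its kernel is spanned by $U'$, and it has exactly one negative eigenvalue, counted with multiplicity.*

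*Proof.* **Algebraic identities.** The operator $\nabla$ is skew-adjoint and injective, with dense range. Both $G\nabla G^*$ and the constant $\nabla$ solve $\dot Y=-\nabla wY+Yw\nabla$, with the same initial value. Hence

$$G\nabla G^*=\nabla,\qquad M\nabla=\nabla(M^{-1})^*,\qquad M^{-1}\nabla=\nabla M^*. \tag{11}$$

By (10) and (11), $\nabla L\nabla=\nabla L^*\nabla$, so $L=L^*$. Similarly, $\nabla M^*LM=M^{-1}\nabla LM=\nabla L$, so $M^*LM=L$. By (9), $\nabla L\Lambda=-TU'=-T^2\nabla Q$, so $L\Lambda=-T^2Q$.

To find the spectrum, replace $w$ by $sw$ with $0\le s\le1$. This gives operators $G_s,M_s,L_s$ that are analytic in $s$ and satisfy (10) and (11). Each $L_s$ is self-adjoint, $L_0=I$, and $L_1=L$.

**Essential spectrum.** Multiplication by $w(t)-\sigma_0$ is compact. By Duhamel's formula, $L_s$ is a compact perturbation of the corresponding operator with constant coefficient $s\sigma_0$. By (10), that operator has Fourier symbol

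$$\frac{\sin(\xi-\beta\sin\xi)}{\sin\xi},\qquad \beta=\frac{s\sigma_0}{c}\in[0,1).$$

The map $\xi\mapsto\xi-\beta\sin\xi$ is a diffeomorphism of $[0,\pi]$. The symbol is therefore positive, with endpoint values $1\mp\beta$. It is bounded below by a positive constant, uniformly in $s$.

**Kernel.** Let $s>0$. By (10), $\ker L_s=\ker(M_s-1)\oplus\ker(M_s+1)$. If $M_sv=\pm v$, the corresponding solution has the form

$$v_j(t)=(\pm1)^j\phi(j-ct),\qquad \int|\phi|^2=c\int_0^T\|v(t)\|^2dt<\infty.$$

The equation becomes $c\phi'=\pm s\nabla(w\phi)$, that is, $c\phi=\pm sK(w\phi)$. Thus $\sqrt w\,\phi$ is an eigenfunction of $B_w$ with eigenvalue $\pm c/s$.

By Theorem 1(b), the sign is $+$, the parameter is $s=c/\lambda_1$ or $s=1$, and the kernel is at most one-dimensional. Both values of $s$ occur. Take $\phi=K(\sqrt w\,\phi_1)$ for the first and $\phi=U'$ for the second. These functions lie in $H^1(\mathbb R)$, so their restrictions to $\mathbb Z$ lie in $\ell^2$.

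**Direction of crossing.** Put $N_s=\int_0^TG_s^*wG_s\,dt$, so that $\langle N_sv,v\rangle>0$ for $v\ne0$. Duhamel's formula and (11) give

$$\partial_sM_s=-M_s\nabla N_s,\qquad \partial_sM_s^{-1}=\nabla N_sM_s^{-1}.$$

Therefore

$$\partial_sL_s=-\tfrac12\big((M_s^{-1})^*N_s+N_sM_s^{-1}\big).$$

Every nonzero kernel vector satisfies $M_sv=v$, so $\langle\partial_sL_sv,v\rangle=-\langle N_sv,v\rangle<0$.

Starting from $L_0=I$, one eigenvalue thus becomes negative at $s=c/\lambda_1$. A second reaches zero from above at $s=1$. There are no other crossings. ∎

*Proof of Theorem 2.* The form $[v,v]=\langle Lv,v\rangle$ descends to $\ell^2/\mathbb RU'$. There it is $M$-invariant, is represented by an invertible operator, and has index one. Moreover,

$$[\Lambda,v]=-T^2\langle Q,v\rangle,\qquad [\Lambda,\Lambda]=-T^2E'(c).$$

If $E'(c)\ne0$, the quotient splits, orthogonally for this form, as $\mathbb R\Lambda\oplus Y$ with $Y=Q^\perp/\mathbb RU'$. By (9), $M$ fixes $\Lambda$ in the quotient, so it preserves $Y$.

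(a) If $E'(c)>0$, then $\Lambda$ accounts for the negative direction, and the form is coercive on $Y$. The powers $M^n$, $n\in\mathbb Z$, are therefore uniformly bounded on the quotient. Since $v(nT+t)=S^{-n}G(t)M^nv(0)$, the estimate follows.

(b) If $E'(c)<0$, the form has index one on $Y$. We use Krein's fixed point argument. Write $Y=\mathbb R\oplus Y_+$, with $Y_+$ a Hilbert space, so that the form at $(\tau,y)$ is $\|y\|^2-\tau^2$. For $\|y\|\le1$, the vector $M(1,y)=(\tau(y),\zeta(y))$ satisfies $\|\zeta\|\le|\tau|$ and $\tau\ne0$. The map $y\mapsto\zeta(y)/\tau(y)$ is a weakly continuous self-map of the closed unit ball. By the Schauder–Tychonoff theorem it has a fixed point. Thus $M$ has an eigenvector $v\in Y$ with a real eigenvalue $Z$.

Since $\ker(M-1)=\mathbb RU'$, (9) gives the implication

$$v\in\ell^2,\quad Mv-v\in\operatorname{span}(U')\quad\Longrightarrow\quad v\in\operatorname{span}(U',\Lambda). \tag{12}$$

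This excludes $Z=1$. Adding a multiple of $U'$ to $v$ then gives a true eigenvector in $\ell^2$. Also $Z\ne-1$, because $\ker(M+1)=0$. Finally, the symmetry $(j,t)\mapsto(-j,-t)$ of (4) conjugates $M$ to $M^{-1}$. So both $Z$ and $1/Z$ are eigenvalues, and one of them has modulus greater than one. ∎

## 5. Decay in a weighted space

Let $f$ now be as in Theorem 3. Put $q=p+1$ in case (a) and $q=2$ otherwise. Let $\alpha\in(0,1]$ be a local Hölder exponent of $f'$, and take $\gamma$ from Theorem 1(c). Fix $a>0$ with

$$qa<\alpha\gamma,\qquad e^a\sigma_0<c. \tag{13}$$

Let $X$ be the space of sequences with $\|v\|_X=\|(e^{aj}v_j)\|_{\ell^2}<\infty$. We complexify it for spectral statements.

On $X$, the operator $M$ is a compact perturbation of $Se^{-T\sigma_0\nabla}$. The symbol of the latter has modulus

$$\exp(-a+T\sigma_0\sinh a\cos\xi)<1.$$

Hence there is an invariant splitting $X=X_u\oplus X_s$. Here $X_u$ is the finite-dimensional spectral subspace for $|Z|\ge1$, and $M$ has spectral radius less than one on $X_s$. By (9), $X_u$ contains $U'$ and $\Lambda$. Nonlinear stability will follow from the property

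$$X_u=\operatorname{span}(U',\Lambda). \tag{S}$$

**Lemma 7.** *Suppose that $E'(c)>0$. Then all eigenvalues of $M$ on $X_u$ have modulus one. The generalized eigenspace for $1$ is $\operatorname{span}(U',\Lambda)$, and every other eigenvalue has an eigenvector in $\ell^2$.*

*Proof.* Let $P$ be the projection onto $X_u$. By density and finite dimensionality, every element of $X_u$ is $Pv$ for some finitely supported $v$. Put

$$d_m(v)=\inf_\kappa\|v-\kappa U'\|_{\ell^2([-m,m])}.$$

Since $M^n(v-Pv)\to0$ in $X$, Theorem 2(a) gives

$$\limsup_{n\to\infty}d_m(M^nPv)\le C\|v\|_{\ell^2}\qquad\text{for every }m. \tag{14}$$

For large $m$, $d_m$ is a norm on $X_u/\mathbb CU'$. So $M$ is power bounded on this quotient. Its eigenvalues there have modulus at least one, so it is diagonalizable with eigenvalues of modulus exactly one.

If $Pv$ represents an eigenvector of the quotient, then $d_m(M^nPv)=d_m(Pv)$. Letting $m\to\infty$ in (14) shows that $Pv\in\ell^2$. If the eigenvalue is $1$, apply (12). Otherwise, add a multiple of $U'$ to obtain a true eigenvector. ∎

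Thus (S) holds in case (b) of Theorem 3. In case (a), scaling gives $E(c)=c^{(p+1)/(p-1)}E(1)$, so $E'>0$. Then (S) follows from the next lemma.

**Lemma 8.** *If $f(u)=u^p$ for $u\ge0$, with $p>1$, then $M$ has no eigenvalue $Z\ne1$ with $|Z|=1$ on $\ell^2$.*

*Proof.* Suppose that $Mv=Zv$ with $v\ne0$. We already know that $Z\ne-1$. By (10), $v=\nabla z(0)$, where $z(0)=2Lv/(Z-Z^{-1})\in\ell^2$. Let $z(t)$ solve

$$\dot z=-w(t)\nabla z. \tag{15}$$

Then $\nabla z$ solves (4). Injectivity of $\nabla$ gives $Sz(t+T)=Zz(t)$. Thus $z_j(t)=Z^jy(j-ct)$ with $y\in H^1(\mathbb R)$.

**Decay.** We claim that $|y|\le C_\theta Q^\theta$ for every $\theta\in(0,1)$. By (15), $|y|\le\mathcal I|y|$, where

$$\mathcal Ig(x)=\frac1{2c}\int_x^\infty w(s)\big(g(s+1)+g(s-1)\big)\,ds.$$

For $x\ge1$, (3) gives $cU(x)\le Q(x-1)$. Since $Q=U^p$, the ratio $Q(x-1)/Q(x)$ tends to infinity. Hence, for large $x$,

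$$-(Q^\theta)'=\frac{w}{2c}\,\theta Q^{\theta-1}\big(Q(x-1)-Q(x+1)\big)\ge\frac w{2c}\big(Q(x-1)^\theta+Q(x+1)^\theta\big).$$

Also, $w$ is integrable. We can therefore choose $R$ so that $\mathcal IQ^\theta\le Q^\theta$ and $\mathcal I1\le\frac12$ on $[R,\infty)$.

Choose $C_\theta$ so that the claim holds on $[R-1,R]$. Then $m=\sup_{x\ge R-1}(|y|-C_\theta Q^\theta)_+$ satisfies $m\le m/2$, so $m=0$. The argument at $-\infty$ is symmetric.

**Virial identity.** Write $u_j=U(j-ct)$ and $Q_j=Q(j-ct)$. The sequence $Q_j$ is a positive solution of (15). Set

$$\psi_j=z_j/Q_j,\qquad \mu_j=\dot Q_j/Q_j,\qquad A_j=Q_jQ_{j+1},\qquad \mathcal V=\sum_j\dot u_jQ_j|\psi_j|^2.$$

From $\dot u=-\nabla Q$, $w\dot u=\mu Q$ and (15), we obtain

$$\frac d{dt}(\dot u_jQ_j)=-\tfrac12\big[A_j(\mu_j+\mu_{j+1})-A_{j-1}(\mu_{j-1}+\mu_j)\big],$$

$$\dot u_jQ_j\dot\psi_j=-\tfrac12\mu_j\big[A_j(\psi_{j+1}-\psi_j)+A_{j-1}(\psi_j-\psi_{j-1})\big].$$

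Collecting the coefficient of each $A_j$ gives

$$\dot{\mathcal V}=-\frac12\sum_jA_j(\mu_{j+1}-\mu_j)\,|\psi_{j+1}-\psi_j|^2. \tag{16}$$

To justify the rearrangement, note that $|\dot Q_j|\le CQ_j^{1-1/p}$. The terms of $\mathcal V$ are $O(Q_j^{2\theta-1})$, and each term of the derivative containing $A_j$ is $O(A_j^{1-1/p-2(1-\theta)})$. For $\theta$ close to $1$, all the series converge absolutely and locally uniformly in $t$.

By (7), $\mu_j=-cp\,(U'/U)(j-ct)$ is strictly increasing in $j$. Since $|Z|=1$, we have $\mathcal V(T)=\mathcal V(0)$. So (16) forces $\psi_j(0)$ to be independent of $j$. Then $v$ is a multiple of $\nabla Q=cU'$, and $Z=1$. This is a contradiction. ∎

### Property (S) for polynomial fluxes

Let $f$ be as in Theorem 3(c), of degree $p$. Put

$$c=\varepsilon^{1-p},\qquad V_\varepsilon=\varepsilon U_c,\qquad f_\varepsilon(V)=\varepsilon^pf(V/\varepsilon).$$

Then $V_\varepsilon$ is the pulse of speed one for $f_\varepsilon$, and it has the same monodromy operator as $U_c$. The flux $f_\varepsilon$ is polynomial in $(\varepsilon,V)$, and $f_0$ is a positive multiple of $V^p$. Let $V_0$ be its pulse of speed one.

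The implicit function argument of Theorem 1(c) shows that $V_\varepsilon$ is locally continuous in some $C_\gamma$ for $0\le\varepsilon<\sigma_0^{-1/(p-1)}$. The analytic implicit function theorem, applied to the polynomial equation, then shows that $V_\varepsilon$ is analytic, including at $\varepsilon=0$. In particular, $E=\varepsilon^{-p-1}e(\varepsilon)$ with $e$ analytic and $e(0)>0$. So $E'(c)>0$ for large $c$.

Fix $\varepsilon_1<c_*^{-1/(p-1)}$. By compactness, one choice of $\gamma$ and $a$ works on all of $[0,\varepsilon_1]$. The operator $M$ on $X$ is analytic in $\varepsilon$, by its Dyson series.

Near a given parameter, choose a circle of radius slightly less than one that avoids the spectrum. The characteristic polynomial of the part of $M$ outside this circle is real and has analytic coefficients. By (9) it has the form $(Z-1)^2\prod_i(Z-Z_i)$. Hence

$$\Delta(\varepsilon)=\prod_{i,j}(1-Z_iZ_j)$$

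is analytic near that parameter.

By Lemma 7, $|Z_i|\le1$ for all $i$. Therefore $\Delta(\varepsilon)=0$ exactly when some $|Z_i|=1$, that is, exactly when (S) fails. The failure set is thus locally the zero set of an analytic function. It does not contain $0$, by Lemmas 7 and 8. By connectedness it is finite in $[0,\varepsilon_1]$. This proves (S) for the speeds claimed in Theorem 3(c).

## 6. Nonlinear stability

The following proposition completes the proof of Theorem 3.

**Proposition 9.** *If $E'(c)>0$ and (S) holds, then $U_c$ is asymptotically stable in $\ell^q$.*

*Proof.* Equation (1) is locally well posed in $\ell^q$ and conserves $H$. For small $r\in\ell^q$ we have $H(r)\asymp\|r\|_q^q$. For scalars in a bounded set,

$$|f(r)|\le C|r|^{q-1},\qquad |f(W+r)-f(W)-f(r)|\le C|W|^\alpha|r|. \tag{17}$$

Renorm $X$ so that $\|Mv\|_X\le\rho\|v\|_X$ on $X_s$, with $\rho<1$. Put

$$|v|_{\rm loc}=\sup_je^{-a|j|}|v_j|,$$

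so that $|v|_{\rm loc}\le C\|v\|_X$. By (S) and the inverse function theorem, the map

$$(c',y,v)\mapsto U_{c'}(\cdot-y)+v \tag{18}$$

is a $C^1$ diffeomorphism from a neighbourhood of $(c,0,0)$ in $\mathbb R^2\times X_s$ onto a neighbourhood of $U$ in $X$.

Let $b(t)$ be the solution of (1) with $b(0)=u(0)-U$. By energy conservation it is global, and $\|b(t)\|_q\le C\delta$. We construct times $t_n$ and decompositions

$$S^nu(t_n)=U_{c_n}(\cdot-y_n)+r^n,\qquad r^n=b^n+v^n,\qquad b^n=S^nb(t_n),\qquad v^n\in X_s,$$

starting from $t_0=0$, $c_0=c$, $y_0=0$ and $v^0=0$. Write

$$\beta_n=|b^n|_{\rm loc},\qquad \epsilon_n=\|v^n\|_X+\beta_n.$$

Take $\eta$ small, and then $\delta$ much smaller. The constants below do not depend on $\eta$, $\delta$ or $m$. Assume inductively that

$$|c_n-c|+|y_n|+\|v^n\|_X+\|r^n\|_q\le\eta\qquad(n\le m). \tag{19}$$

**Step 1: advancing one site.** Let $\tau_n=(1-y_n)/c_n$ and $t_{n+1}=t_n+\tau_n$. For $0\le t\le\tau_n$ put

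$$W(t)=U_{c_n}(\cdot-y_n-c_nt),\quad r(t)=S^nu(t_n+t)-W(t),\quad \tilde b(t)=S^nb(t_n+t),\quad v=r-\tilde b.$$

By Gronwall's inequality, the solution exists on this interval and

$$\|r(t)\|_q\le C\|r^n\|_q,\qquad C^{-1}\beta_n\le|\tilde b(t)|_{\rm loc}\le C\beta_n. \tag{20}$$

Since $W$ and $\tilde b$ both solve (1),

$$\dot v=-\nabla\big[f(W+\tilde b+v)-f(W+\tilde b)\big]-\nabla\big[f(W+\tilde b)-f(W)-f(\tilde b)\big].$$

The first bracket equals $\tilde wv$ with $\|\tilde w-w(t)\|_\infty\le C\eta^\alpha$. The second has $X$-norm at most $C\beta_n$, by (13) and (17). Also $|\tau_n-T|\le C\eta$. Duhamel's formula gives $\|v(t)\|_X\le C\epsilon_n$ and

$$\|Sv(\tau_n)-Mv^n\|_X\le C\eta^\alpha\|v^n\|_X+C\beta_n.$$

We have $SW(\tau_n)=U_{c_n}$. Define $(c_{n+1},y_{n+1},v^{n+1})$ as the preimage of $U_{c_n}+Sv(\tau_n)$ under (18). Comparing it with $(c_n,0,Mv^n)$ yields

$$|c_{n+1}-c_n|+|y_{n+1}|+\|v^{n+1}-Mv^n\|_X\le C\eta^\alpha\|v^n\|_X+C\beta_n. \tag{21}$$

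For small $\eta$ it follows that

$$\|v^{n+1}\|_X\le\tfrac12(1+\rho)\|v^n\|_X+C\beta_n. \tag{22}$$

**Step 2: the small solution is left behind.** Fix $\bar c\in(e^a\sigma_0,c)$. Let $\chi(x)=(1+e^{-ax})^{-1}$, so that $|\chi''|\le a\chi'$. The local energy law is

$$\frac d{dt}\Phi(b_j)=\tfrac12\big(f(b_{j-1})f(b_j)-f(b_j)f(b_{j+1})\big).$$

Moreover, $f(s)^2\le2(\sigma_0+o(1))\Phi(s)$ as $s\to0$. Hence, for any Lipschitz path $\xi(t)$ with $\dot\xi\ge\bar c$,

$$\begin{aligned}\frac d{dt}\sum_j\chi(j-\xi)\Phi(b_j)&\le-\sum_j\chi'(j-\xi)\Big(\bar c\,\Phi(b_j)-\tfrac12e^af(b_j)^2\Big)\\&\le-C^{-1}\sum_je^{-a|j-\xi|}|b_j|^q.\end{aligned} \tag{23}$$

Let $x(t)$ be piecewise linear with $x(t_n)=n$. Its slope is $c+O(\eta)>\bar c$. Integrating (23) with $\xi=x$ and using (20), we get $\sum_{n\le m}\beta_n^q\le C\delta^q$. Also $\beta_{m+1}\le C\delta$. By (22) and Young's convolution inequality,

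$$\sum_{n\le m+1}\epsilon_n^q\le C\delta^q. \tag{24}$$

**Step 3: the energy of the remainder.** During one step, $|r(t)|_{\rm loc}\le C\epsilon_n$, and

$$\frac d{dt}H(r)=\big\langle\nabla f(r),\,f(W+r)-f(W)-f(r)\big\rangle.$$

By (13) and (17), the right side is $O(\epsilon_n^q)$. At the end of the step, (21) gives

$$|r^{n+1}_j-(Sr(\tau_n))_j|=|U_{c_n}(j)-U_{c_{n+1}}(j-y_{n+1})|\le C\epsilon_ne^{-\gamma|j|}.$$

This correction also changes $H$ by $O(\epsilon_n^q)$. Hence

$$|H(r^{n+1})-H(r^n)|\le C\epsilon_n^q. \tag{25}$$

Since $\|r^{m+1}\|_q\le C\eta$ is small, (24) and (25) imply $\|r^n\|_q\le C\delta$ for all $n\le m+1$.

**Step 4: the speed.** The bound $|\Phi(W+r)-\Phi(W)-\Phi(r)|\le C|W||r|$ and conservation of energy give

$$H(u(0))=E(c_n)+H(r^n)+O(\epsilon_n). \tag{26}$$

Comparing with $n=0$ and using $E'(c)>0$, we find that $|c_n-c|\le C\delta$ for $n\le m+1$. Together with (21), (24) and Step 3, this bounds the left side of (19) by $C\delta<\eta$ at $n=m+1$. The induction closes.

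**Step 5: convergence.** By (24), $\epsilon_n\to0$, and so $y_n\to0$ by (21). By (25), $H(r^n)$ converges. Then (26) shows that $c_n$ converges to some $c_+$ with $|c_+-c|\le C\delta$. Thus $\tau_n\to1/c_+$ and $x(t)/t\to c_+$. The uniform $\ell^q$ estimate follows from (20).

It remains to prove convergence on $\{j\ge x(t)-R\}$. The contribution of $v$ tends to zero, because $\|v(t)\|_X\le C\epsilon_n$. For $b$, apply (23) with $\xi=\bar ct+\xi_0$. Since $x(t)-\bar ct\to\infty$,

$$\limsup_{t\to\infty}\sum_{j\ge x(t)-R}\Phi(b_j(t))\le\sum_j\chi(j-\xi_0)\Phi(b_j(0)).$$

The right side tends to zero as $\xi_0\to\infty$. ∎
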